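\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{setup}[subsubsection]{Setup}
\newtheorem{notation}[subsubsection]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\ft}{\mathfrak t}
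\newcommand{\fg}{\mathfrak g}
\newcommand{\fC}{\mathfrak C}
\newcommand{\iso}{\mathrm{iso}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}

\title{Algebraicity and denominators of isomonodromic deformations of geometric origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lam and Litt conjectured that a leaf of the isomonodromy foliation is algebraic exactly when its Taylor expansion is integral, and proved this for leaves through Picard--Fuchs equations. We extend their theorem to direct summands of Picard--Fuchs equations in three cases: the adjoint monodromy has rational traces, the rank is two, or one fibre of the family has abelian motive. We also locate the denominators. Along a transcendental leaf through a Picard--Fuchs equation, almost every prime $p$ occurs in a denominator, for the first time in degree exactly $np$, where $n$ is the order of the first obstruction to deforming the Hodge filtration. The same formula holds for an arbitrary summand at a set of primes of positive density. We also prove the Grothendieck--Katz conjecture for summands of Gauss--Manin connections with rational traces.
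\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which primes divide the denominators of a transcendental solution to an algebraic differential equation, and how early in its Taylor series do they appear? For an algebraic function only finitely many primes occur, by a theorem of Eisenstein. Lam and Litt \cite{LL25} conjectured the converse at non-singular points. Their main theorem proves it for isomonodromy equations when the initial condition is a Picard--Fuchs equation, that is, the \emph{whole} of the $i$-th cohomology of a smooth projective family.

Their argument uses that such an equation is fixed by the crystalline Frobenius. A direct summand need not be, and the same difficulty has left the $p$-curvature conjecture open for summands since the work of Katz \cite{Kat72}. In this paper we prove the conjecture of Lam and Litt for a large class of summands, and we determine where the denominators first appear.

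\subsection{The conjecture}

\begin{notation}\label{notation}
Let $R\subset\CC$ be a finitely generated ring, $S$ a smooth $R$-scheme with $S_\CC$ connected, and $s\in S(R)$. Let $\overline X\to S$ be smooth and projective with geometrically connected fibres, $D\subset\overline X$ a relative simple normal crossings divisor, and $X=\overline X\setminus D$. After localizing $R$, write the completion of $S$ along $s$ as $\operatorname{Spf}R[[t]]$, with $t=(t_1,\dots,t_d)$. Put $\ft=(t_1,\dots,t_d)$, and $\Lambda_m=\Lambda[t]/\ft^m$ for an $R$-algebra $\Lambda$.

A \emph{flat bundle} is a vector bundle with an integrable logarithmic connection relative to the base. We fix a flat bundle $E$ on $(\overline X_s,D_s)$, with local system $\V$ on $X_s(\CC)$.
\end{notation}

A \emph{deformation} of $E$ over $\Lambda_m$ is a flat bundle on $(\overline X,D)\times_S\Spec\Lambda_m$ together with an identification of its reduction modulo $\ft$ with $E_\Lambda$. When $\Q\subset\Lambda$ there is a distinguished one, the isomonodromic deformation $E^\iso_m$. A deformation is a \emph{model} if it is isomorphic to $E^\iso_m$, as a deformation, after tensoring with $\Q$.

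The leaf through $E$ is \emph{integral} if there is a model over $R[[t]]$. It is \emph{$\omega(p)$-integral} if for each integer $c>0$ there is a model over $(R\otimes\Z_{(p)})_{cp}$ for almost all $p$. In both definitions $R$ may first be enlarged. The leaf is \emph{algebraic} if $E$ extends isomonodromically over a smooth connected pointed variety dominating $(S_\CC,s)$.

\begin{conjecture}[{\cite[Conjecture 6.1.1]{LL25}}]\label{conj}
Algebraicity, integrality and $\omega(p)$-integrality of the leaf through $E$ are equivalent.
\end{conjecture}

\begin{definition}\label{def:geometric}
The flat bundle $E$ is \emph{of geometric origin} if its residues have eigenvalues in $[0,1)$, and there are a dense open $U\subset X_{s,\CC}$, a smooth projective $\pi:Y\to U$ and an integer $i$ such that $\V|_U$ is a direct summand of $\LL_\CC$, where $\LL=R^i\pi_*\Q$. It is a \emph{Picard--Fuchs equation} if one can take $\V|_U=\LL_\CC$.
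\end{definition}

Lam and Litt prove Conjecture \ref{conj} for Picard--Fuchs equations with $U=X_{s,\CC}$ \cite[Theorem 1.2.4]{LL25}.

\subsection{Main results}

Let $E$ be of geometric origin. Let $G$ be the Zariski closure of the monodromy group of $\V$, and $\fg\subset\End(\V)$ the local system given by the adjoint representation of $G$. For $x\in U(\CC)$, let
\[
Z\subset\End H^i(Y_x,\Q)
\]
be the centre of the commutant of the connected algebraic monodromy group of $\LL$. The elements of $Z$ are Hodge classes (see \S\ref{ss:finite}).

\begin{theorem}\label{thm:A}
Conjecture \ref{conj} holds for $E$ of geometric origin in each of the following cases:
\begin{enumerate}
\item[(a)] the monodromy of $\fg$ has rational traces on a subgroup of finite index;
\item[(b)] for some $x\in U(\CC)$, the elements of $Z$ are motivated classes in the sense of \cite{And96};
\item[(c)] $E$ has rank at most $2$.
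\end{enumerate}
\end{theorem}

Case (a) asks nothing of $Y$ or of the other summands. It holds whenever the traces of $\V$ lie in $\Q$ or in an imaginary quadratic field, since every Galois conjugate of $\V$ is then $\V$ or $\overline\V\simeq\V^\vee$. In particular it contains the theorem of Lam and Litt.

Case (b) asks nothing of the summand. It holds if $i=1$, or if a single fibre $Y_x$ has abelian motive, for example if it is a product of curves, abelian varieties and K3 surfaces \cite[\S0.6]{And96}. It always holds under the Hodge conjecture. Case (c) covers every initial condition of geometric origin for the rank two Schlesinger systems, and so for Painlev\'e VI.

Applying (a) to the direct sum of the Galois conjugates of $\V$ gives a criterion with no extra hypothesis.

\begin{corollary}\label{cor:conj}
Let $E$ be of geometric origin. Its leaf is algebraic if and only if, for every $\gamma\in\Aut(\CC)$, the leaf through the Deligne extension of $\V^\gamma$ is $\omega(p)$-integral.
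\end{corollary}

Now let $R=\OO_K[1/N]$ for a number field $K\subset\CC$. For a place $v\nmid N$, put
\[
m_v(E)=\sup\{m : E\text{ has a model over }(\OO_{K_v})_m\}.
\]
This is the first degree in which $v$ appears in a denominator of the leaf.

\begin{theorem}\label{thm:B}
Let $R=\OO_K[1/N]$ and let $E$ be any flat bundle of geometric origin. There are $n\in\Z_{>0}\cup\{\infty\}$ and a number field $K'$ such that
\[
m_v(E)=np
\]
for almost all primes $p$ that split completely in $K'$, and all $v\mid p$. Moreover:
\begin{enumerate}
\item if $E$ is a Picard--Fuchs equation, one can take $K'=\Q$;
\item if $E$ satisfies \textup{(a)}, then $n=\infty$ if and only if the leaf is algebraic.
\end{enumerate}
\end{theorem}

The number $n$ is the order to which the Hodge filtration deforms along the leaf, after pullback to a suitable family of curves (Definition \ref{def:n}). Thus $\omega(p)$-integrality makes this filtration deform to all orders for \emph{every} $E$ of geometric origin. For a transcendental leaf through a Picard--Fuchs equation, the theorem of Lam and Litt says that $m_v(E)/p$ is bounded along some infinite set of places. Theorem \ref{thm:B} says that it is eventually constant, and gives its value. Part (2) fails without (a); see Example \ref{ex:shimura}.

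\begin{remark}\label{rem:short}
We do not prove Conjecture \ref{conj} for all flat bundles of geometric origin. That would imply the $p$-curvature conjecture for arbitrary summands of Gauss--Manin connections, by the argument of \cite[\S13]{LL25}. What is missing is the conclusion of Proposition \ref{prop:summands}(3) without hypothesis (b).
\end{remark}

\subsection{Relationship to the $p$-curvature conjecture}

The method also settles a new case of the Grothendieck--Katz conjecture.

\begin{theorem}\label{thm:C}
Let $E$ be of geometric origin, with vanishing $p$-curvature for almost all $p$. Then $\V$ is unitary. If $E$ satisfies \textup{(a)}, for example if $\V$ has rational traces, then $\V$ has finite monodromy.
\end{theorem}

\subsection{Proofs}

After reduction to curves over a number field, there are two new steps.

The first is a computation of leading terms. A divided Frobenius $\Phi_v$ turns a filtered deformation modulo $\ft^m$ into a deformation modulo $\ft^{pm}$, and respects isomonodromy. Suppose that the Hodge filtration of $E'$ is first obstructed in degree $n$. We alter the isomonodromic deformation in degree $n$ by a class $\xi$, chosen so that the filtration extends, and apply $\Phi_v$. The result is integral, and differs from the isomonodromic deformation of $\Phi_v(E')$ in degree $np$ by the Frobenius of $\xi$. Since $\xi\notin F^0$, this difference is not integral. Hence $m_v(\Phi_vE')=np$.

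The second step controls the way $\Phi_v$ permutes the irreducible summands of a Picard--Fuchs equation. By the crystalline comparison theorem, this permutation is governed by the Galois action on $Z\otimes\Q_p$. These actions have bounded order and are unramified outside a set independent of $p$, so one number field trivializes them all. At primes that split in this field, \emph{every} summand is fixed by Frobenius.

A theorem of Esnault and Kerz then turns the deformation of Hodge filtrations into algebraicity.

\subsection{Related work}

The closest work is \cite{LL25}. From it we take the overall plan of deforming the Hodge filtration and applying \cite{EK}, the uniqueness of integral models, and the use of $\Phi_v$ to construct them. The functor $\Phi_v$ comes from \cite{Fal89,LSZ19,EG23}. Lam and Litt pass through the $p$-curvature of the foliation and a $T^1$-lifting argument; the leading term computation replaces both. Their sequel \cite{LL26} concerns the $p$-curvature on the whole moduli space, and Ren \cite{Ren26} studies their linear conjecture for K3 surfaces.

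Andr\'e \cite[\S16]{And04} proved the $p$-curvature conjecture for summands when the motivic Galois group of a fibre is connected. Hypothesis (b), and our use of Chebotarev's theorem under it, follow his idea; compare also \cite[\S3.3]{LL25}. The idea of letting Frobenius permute a finite set of connections is central to the work of Esnault and Groechenig \cite{EG20,EG26}. In \cite[\S8]{EG26} they treat integral local systems that yield $F$-crystals, and deduce the $p$-curvature conjecture for summands that are ``privileged'' with respect to the other summands. Theorem \ref{thm:C} needs no condition on the other summands. The rank two construction in \S\ref{ss:rank2} is due to Simpson and Corlette--Simpson \cite{CS08}.

\section{Preliminaries on isomonodromy}

\subsection{Basic properties in characteristic zero}\label{ss:char0}

Choose, locally on $\overline X$, formal retractions onto $\overline X_s$ that respect $D$. In characteristic zero the pullbacks of $E$ along these retractions are glued by Taylor's formula, and the result is $E^\iso$ \cite[\S7.1, \S B.2]{LL25}. This construction commutes with pullback, base change and tensor operations. Over a field $L$ it gives $\End(E_m^\iso)=\End(E_L)\otimes_LL_m$, where $\End$ denotes horizontal endomorphisms. So \emph{every automorphism of $E_m^\iso$ lifts to $E^\iso_{m+1}$}.

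Let $\cC$ be the logarithmic de Rham complex of $\mathcal End(E)$, put $T_\Lambda(E)=\HH^1(\cC_\Lambda)$, and let $\gr^m$ be the free abelian group on the monomials of degree $m$ in $t$. The obstruction to lifting a deformation from $\Lambda_m$ to $\Lambda_{m+1}$ lies in $\HH^2(\cC_\Lambda)\otimes\gr^m$. If it vanishes, the liftings form a torsor under $T_\Lambda(E)\otimes\gr^m$. We write the action as $M\mapsto M+\xi$.

Let $M$ be a deformation over $L_{m+1}$ whose reduction is isomorphic to $E^\iso_m$. Define its \emph{leading term} $\delta(M)\in T_L(E)\otimes\gr^m$ by
\[
M=E^\iso_{m+1}+\delta(M).
\]
An automorphism of the deformation $E_m^\iso$ acts on the torsor of liftings by a translation. It fixes $E^\iso_{m+1}$ because it lifts, so it acts trivially. Hence $\delta(M)$ does not depend on the chosen isomorphism, and it vanishes exactly when $M\simeq E^\iso_{m+1}$.

By the \emph{orbit} of $\V$ we mean the orbit of its isomorphism class under $\pi_1(S(\CC),s)$.

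\begin{lemma}\label{lem:orbit}
Let $E$ be of geometric origin. Its leaf is algebraic if and only if $\V$ has finite orbit. In that case the leaf is integral.
\end{lemma}

\begin{proof}
A dominant map of smooth connected varieties has image of finite index on fundamental groups, so an algebraic leaf gives a finite orbit.

Conversely, $G^\circ$ is semisimple \cite[4.2.9]{Del71}. Shrink $S_\CC$ to an Artin neighbourhood of $s$. By \cite[Theorem 1.4]{EK}, a local system on $X_s$ with finite orbit and semisimple connected monodromy group extends to $X$ after a finite \'etale base change. The Deligne extension of this local system along $D$ is algebraic \cite{Del70} and restricts to $E$. Spreading it out and completing at a point over $s$ gives a model over $R'[[t]]$, for a finitely generated $R'\supset R$.
\end{proof}

\subsection{Integral models}

Let $R=\OO_K[1/N]$. Throughout, $v$ is a place of residue characteristic $p$, unramified over $\Q$, and $W=\OO_{K_v}$. For almost all $v$ the groups $\HH^j(\cC_W)$ are torsion-free, and we consider only such $v$. The first part of the next lemma is \cite[Corollary 7.5.3]{LL25}.

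\begin{lemma}\label{lem:models}
Any two models over $W_m$ are isomorphic, and every model over $W_m$ lifts to a deformation $M$ over $W_{m+1}$. For any such $M$,
\[
m_v(E)>m\iff\delta(M)\in T_W(E)\otimes\gr^m.
\]
\end{lemma}

\begin{proof}
Two models over $W_{m+1}$ that agree over $W_m$ differ by a class in $T_W(E)\otimes\gr^m$. Over $K_v$ this class is the difference of their leading terms, so it is zero. Uniqueness follows by induction. The obstruction to lifting a model vanishes over $K_v$, and hence over $W$.

If $\delta(M)$ is integral, then $M-\delta(M)$ is a model. Conversely, a model $M'$ over $W_{m+1}$ agrees with $M$ over $W_m$, and then $\delta(M)=M-M'$ is integral.
\end{proof}

In particular, enlarging $K$ does not change $m_v(E)$ for almost all $v$. We will enlarge $K$ and $N$ freely.

\subsection{Reduction to number fields}\label{ss:specialize}

Let $E$ be of geometric origin over a general $R$. Enlarge $R$ so that the following are defined over it: $U$, $Y$ and $x$; maps exhibiting $E|_U$ as a summand of the Gauss--Manin connection; and, in case (b), the auxiliary varieties, polarizations and cycles that define a basis of $Z$. After a localization, $S$, $X$, $U$ and $Y$ form topologically locally trivial families over the complex points of $\Spec R$.

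Choose a point $b:R\to\overline\Q\subset\CC$ in the same connected component as the given embedding. A path between the two identifies the fundamental groups, the outer action of $\pi_1(S)$, and the local systems $\LL$. Along the path, the character of $\V$ varies continuously among the finitely many characters of summands of $\LL_\CC$, so it is constant.

Specialization along $b$ therefore preserves the monodromy, its orbit, and hypotheses (a), (b) and (c). It also preserves integrality, $\omega(p)$-integrality and the vanishing of $p$-curvature. If $R$ was $\OO_K[1/N]$ to begin with, then $b$ restricts to the given embedding of $K$, and $(\overline X,D,E)$ is unchanged. So in proving Theorems \ref{thm:B} and \ref{thm:C}, and in deducing finiteness of the orbit from $\omega(p)$-integrality, we may assume that all the data are defined over a ring $\OO_K[1/N]$.

\subsection{Reduction to curves}\label{ss:curves}

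We may assume $\dim X_s>0$. Fix a subgroup $\Pi\subset\pi_1(U,x)$ of finite index on which $\LL$ has connected algebraic monodromy group. In case (a), take $\Pi$ small enough that $\fg$ has rational traces on it.

A general complete intersection curve of large degree in $\overline X_s$ through $x$ is smooth and transverse to $D_s$. By the Lefschetz theorem, the fundamental group of its intersection with $U$ surjects onto $\pi_1(U)$. The curve moves in a family over a neighbourhood of $s$.

Take the cover of this curve defined by $\Pi$. Then take a further cover, unramified over $x$, on which $Y$ acquires semistable reduction \cite{KKMS}. On the original curve, mark at least three points other than $x$, including the branch points and the points outside $U$. Over an \'etale neighbourhood of $s$ these points extend to disjoint sections, those on $D_s$ being extended along $D$, and the branched cover deforms with them.

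Replacing $S$ by this neighbourhood affects neither the formal leaf nor finiteness of orbits. We obtain the following situation.

\begin{setup}\label{setup}
There are a smooth projective family of connected curves $\overline C\to S$, a union $B$ of disjoint sections, and an $S$-morphism $g:\overline C\to\overline X$ with $g^{-1}(D)\subset B$. Writing $C=\overline C\setminus B$:
\begin{enumerate}
\item $C_s$ is hyperbolic and $x\in g(C_s)\subset U$;
\item the image of $\pi_1(C_s)$ is a subgroup of finite index in $\Pi$;
\item the pullback of $Y$ extends to a semistable projective family $\overline Y\to\overline C_s$.
\end{enumerate}
By (3), $g^*\LL$ has unipotent local monodromy. Let $E^\flat$ be the extension of $g^*E|_{C_s}$ to $\overline C_s$ with nilpotent residues.
\end{setup}

\begin{proposition}\label{prop:curve}
If $g^*\V$ has finite orbit, then so does $\V$. For almost all $v$, we have $m_v(E^\flat)=m_v(E)$.
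\end{proposition}

\begin{proof}
Let $\Pi'$ be the image of $\pi_1(C_s)$ in $\pi_1(X_s)$; it has finite index. Every member of the orbit of $\V$ is a summand of the representation induced from its restriction to $\Pi'$. If there are finitely many such restrictions, the orbit is therefore finite.

The residues of $\mathcal End(E)$ and $\mathcal End(E^\flat)$ have no non-zero integer eigenvalues. So their logarithmic de Rham complexes compute the cohomology of the open varieties $X_s$ and $C_s$ \cite[II, \S\S3, 6]{Del70}. Pullback thus defines a $K$-linear map $\beta:T_K(E)\to T_K(E^\flat)$, which is injective because $\Pi'$ has finite index. Hence, for almost all $v$, a class $\xi\in T_{K_v}(E)$ is integral if and only if $\beta(\xi)$ is.

To a deformation $M$ of $E$ over $W_m$ we now attach a deformation $M^\flat$ of $E^\flat$, by modifications as in \cite[\S12.1]{LL25}. The residues of $g^*E$ have integer eigenvalues. Twist $g^*M$ by a multiple of $B$ to make them all non-positive. For large $p$, distinct eigenvalues differ by units of $W$. So the fibre of the twisted bundle along a section of $B$ decomposes canonically into summands lifting the generalized eigenspaces at $t=0$. Passing to the kernel of the projection onto one summand raises its eigenvalue by $1$. Repeat until all eigenvalues at $t=0$ vanish.

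This operation commutes with the local retractions of \S\ref{ss:char0}, so it takes models to models. Thus $m_v(E^\flat)\ge m_v(E)$. It changes nothing over $C$, so $\delta(M^\flat)=\beta(\delta(M))$ whenever $\delta(M)$ is defined. If $m=m_v(E)$ is finite, lift a model over $W_m$ to a deformation $M$ over $W_{m+1}$. By Lemma \ref{lem:models}, $\delta(M)$ is not integral. Then neither is $\delta(M^\flat)$, and $m_v(E^\flat)=m$.
\end{proof}

\section{Deformations of Hodge filtrations}\label{sec:hodge}

In \S\S\ref{sec:hodge}--\ref{sec:summands} we work on the family of curves $(\overline C,B)$. We write $\LL$ and $\V$ for their pullbacks to $C_s$, and $E$ denotes a flat bundle on $(\overline C_s,B_s)$.

\subsection{The Hodge order}

A \emph{Hodge bundle} is a filtered flat bundle $(E,F)$ over $K$ which over $\CC$ is the canonical extension of a polarizable complex variation of Hodge structure with unipotent local monodromy. We spread it out over $\OO_K[1/N]$. The complex $\cC$ is filtered by
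\[
F^j\cC=[F^j\mathcal End(E)\to F^{j-1}\mathcal End(E)\otimes\Omega^1(\log B_s)].
\]
Over $K$, the associated spectral sequence degenerates at the first page \cite[\S13]{Zuc79}. Hence
\begin{equation}\label{eq:surj}
\HH^j(\cC_K)\to\HH^j(\cC_K/F^0)\quad\text{is surjective for all }j.
\end{equation}

A \emph{transverse filtration} on a deformation is a Griffiths-transverse filtration by subbundles that lifts $F$. Let $M$ be a deformation over $\Lambda_{m+1}$, with a transverse filtration on its reduction over $\Lambda_m$. Lift the filtration locally. The differences between the local lifts, together with their failure to be transverse, define a class
\[
o(M)\in\HH^1(\cC_\Lambda/F^0)\otimes\gr^m
\]
that vanishes exactly when a transverse lift exists (compare \cite[\S7.4]{LL25}). We choose signs so that $o(M+\xi)=o(M)+\bar\xi$, where the bar denotes the image modulo $F^0$. The transverse lifts, if there are any, form a torsor under $\HH^0(\cC_\Lambda/F^0)\otimes\gr^m$. For $a\in\HH^0(\cC_\Lambda)\otimes\gr^m$, the automorphism $1+a$ translates them by $\bar a$.

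\begin{definition}\label{def:n}
The \emph{Hodge order} $n(E)\in\Z_{>0}\cup\{\infty\}$ is the supremum of those $m$ for which $E^\iso_m$ has a transverse filtration.
\end{definition}

\begin{lemma}\label{lem:n}
Let $E$ and $E'$ be Hodge bundles.
\begin{enumerate}
\item Over any field containing $K$, a transverse filtration on $E^\iso_m$ lifts to $E^\iso_{m+1}$ if and only if $m<n(E)$.
\item We have $n(E\oplus E')=\min(n(E),n(E'))$ and $n(\mathcal End\,E)\ge n(E)$. The Hodge order depends only on the underlying local system.
\item If $n(E)=\infty$, then for almost all $v$, every model over every $W_m$ has a transverse filtration.
\end{enumerate}
\end{lemma}

\begin{proof}
Any two transverse filtrations on $E^\iso_m$ differ by an automorphism of the deformation. This follows by induction on $m$, using that automorphisms lift and \eqref{eq:surj} for $j=0$. So the vanishing of $o(E^\iso_{m+1})$ depends neither on the filtration nor on the field. This proves (1).

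The obstruction for a direct sum of filtrations is the direct sum of the obstructions, and a transverse filtration on a bundle induces one on its endomorphisms. This gives the formulas in (2). A polarizable complex variation is a direct sum of variations with irreducible monodromy, and the Hodge filtration on each of these is determined by the monodromy up to shift \cite[1.13]{Del87}. This gives the last claim of (2).

For (3), take $v$ such that $\HH^1(\cC_W/F^0)$ is torsion-free. The successive obstructions vanish over $K_v$ by (1), and hence over $W$.
\end{proof}

\subsection{A criterion for finite orbit}\label{ss:finite}

We use the implication $5)\Rightarrow1)$ of \cite[Theorem 1.1]{EK}. For our family of hyperbolic curves it reads as follows.

\begin{theorem}[Esnault--Kerz]\label{thm:EK}
Consider a polarized $\Q$-variation of Hodge structure on $C_s$ whose monodromy preserves a lattice. If its Hodge filtration extends to a Griffiths-transverse filtration by subbundles of the formal isomonodromic deformation of its Deligne extension, then its local system has finite orbit.
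\end{theorem}

Let $\LL'$ be such a variation. By the theorem of the fixed part, the Deligne torus acts by algebra automorphisms on the commutant of its monodromy. This torus is connected, so it acts trivially on the centre, which is an \'etale algebra. The centre thus consists of Hodge classes.

\begin{corollary}\label{cor:finite}
Suppose that $\LL'$ has unipotent local monodromy, and let $\V'$ be a summand of $\LL'_\CC$. If every Galois conjugate of $\V'$ has infinite Hodge order, then $\V'$ has finite orbit.
\end{corollary}

\begin{proof}
Take the sum of those isotypic components of $\LL'_\CC$ whose type occurs in some conjugate of $\V'$. It is cut out by a rational central idempotent, so it is a polarized $\Q$-subvariation with an invariant lattice. By Lemma \ref{lem:n}, Theorem \ref{thm:EK} applies to it. So it has finite orbit, and hence so do its summands.
\end{proof}

\begin{corollary}\label{cor:adjoint}
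Suppose that \textup{(a)} holds and $n(\V)=\infty$. Then $\V$ has finite orbit.
\end{corollary}

\begin{proof}
By the choice of $\Pi$, the monodromy group $G$ is now connected and semisimple, and $\fg$ is isomorphic to each of its Galois conjugates. It is a summand of $\End(\V)$, which is a summand of $\End(\LL)_\CC$. So $n(\fg)=\infty$, and $\fg$ has finite orbit by Corollary \ref{cor:finite}.

The members of the orbit of $\V$ are given by Zariski-dense homomorphisms $\pi_1(C_s)\to G$. If two of them have isomorphic adjoint representations, an intertwiner normalizes $G^{\rm ad}\subset GL(\fg)$, so the two maps to $G^{\rm ad}$ differ by an automorphism of $G^{\rm ad}$. As $\operatorname{Out}(G^{\rm ad})$ is finite, the maps to $G^{\rm ad}$ fall into finitely many conjugacy classes. Each has finitely many lifts to $G$, since $G$ has finite centre and $\pi_1(C_s)$ is finitely generated.
\end{proof}

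\subsection{Rank two}\label{ss:rank2}

The following is known; see \cite[\S9]{CS08}. We recall the proof.

\begin{lemma}\label{lem:rank2}
If $\V$ has rank $2$ and $G=SL_2$, then $\V$ is a summand of the first cohomology of a polarized abelian scheme over $C_s$.
\end{lemma}

\begin{proof}
The $\Q$-span $Q$ of the monodromy group is a quaternion algebra over the trace field $L$. Its $\Z$-span is an order, since $\LL$ has an invariant lattice. Each conjugate of $\V$ is an irreducible summand of $\LL_\CC$, so it carries a polarized complex variation with either one Hodge type or two adjacent ones. In particular it preserves a Hermitian form and has real traces. So $L$ is totally real.

Choose a totally imaginary quadratic extension $L'/L$ inside $Q$. The reduced norm defines a monodromy-invariant Hermitian form $h$ on the right $L'$-vector space $Q$. We have $Q\otimes_\Q\CC=\bigoplus_{\tau:L'\to\CC}\V^\tau$, and by Schur's lemma $h_\tau$ is a real multiple of the polarization of $\V^\tau$.

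For one $\tau$ in each conjugate pair, renumber the Hodge types of $\V^\tau$ to lie in $\{(1,0),(0,1)\}$, and give $\V^{\bar\tau}$ the conjugate decomposition. This makes $Q$ a variation of weight one. It is polarized by $\operatorname{Tr}_{L'/\Q}(\alpha h)$, for a totally imaginary $\alpha\in L'$ with suitable signs at the infinite places. By \cite[4.4.3]{Del71} it comes from an abelian scheme.
\end{proof}

\section{Frobenius and the first denominator}\label{sec:frob}

\subsection{Crystalline pullback}

Let $p>2$. We consider $p$-adic completions $\fC$ of smooth projective pointed curves over finite free $W$-algebras. By Grothendieck's existence theorem, flat bundles on $\fC$ and their morphisms are algebraic, and their cohomology is the algebraic one. A \emph{coordinate} is a local \'etale coordinate $z$ such that $dz/z$ is a basis of the logarithmic differentials. Put $\partial=z\,d/dz$.

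A \emph{lattice} is a vector bundle $P$ with a logarithmic connection on $P[1/p]$. Call it \emph{small} if
\[
\nabla_\partial^jP\subset p^{-\min(j,\,p-1)}P\qquad\text{for all }j\ge0.
\]
This condition is independent of the coordinate, and flat bundles satisfy it.

Let $\fC/\Lambda$ and $\fC'/\Lambda'$ be two such curves, and fix a ring map $\Lambda\to\Lambda'$. Let $f:\fC'/p\to\fC/p$ be a compatible morphism, under which equations of marked points pull back to units times powers of such equations. Locally $f$ has lifts with the same property. For two lifts $f_1,f_2$, put $h=\log(f_1^*z/f_2^*z)\in p\OO$. Taylor's formula
\begin{equation}\label{eq:taylor}
f_1^*e\longmapsto\sum_{j\ge0}\frac{h^j}{j!}\,f_2^*(\nabla_\partial^je)
\end{equation}
defines horizontal isomorphisms $f_1^*P[1/p]\simeq f_2^*P[1/p]$. They are independent of $z$ and satisfy the cocycle condition; see \cite[\S II]{Fal89} or \cite[\S3]{EG23}. The valuation of $p^j/j!$ tends to infinity and is at least $\min(j,p-1)$. So for small $P$, the series converges and identifies $f_1^*P$ with $f_2^*P$.

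We obtain a lattice $f^*P$ on $\fC'$. The functor $f^*$ is exact and additive, so it respects isogenies. On flat bundles it is compatible with composition.

Extend the Frobenius $\sigma$ of $W$ by $t_j\mapsto t_j^p$, giving maps $W_m\to W_{pm}$. Let $\fC_m$ be the completion of $(\overline C,B)$ over $W_m$. The absolute Frobenius of $\fC_{pm}/p$ factors through a morphism $\Fr:\fC_{pm}/p\to\fC_m/p$. Its local lifts send $dz/z$ to a multiple of $p$. So $\Fr^*P$ is a flat bundle for every small $P$. We use the same notation for its reductions modulo lower powers of $\ft$.

Let $E$ be a Hodge bundle with filtration in degrees $[0,w]$, and assume from now on that $p\ge2w+2$. Let $M$ be a deformation over $W_m$ with a transverse filtration. The lattice $\widetilde M=\sum_jp^{-j}F^jM$ satisfies $\nabla_\partial^j\widetilde M\subset p^{-\min(j,w)}\widetilde M$, so it is small. Put
\[
\Phi_v(M)=\Fr^*\widetilde M.
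\]
This is a flat bundle over $W_{pm}$ with the same generic fibre as $\Fr^*M$. Its reduction modulo $\ft$ depends only on $E$, and we call it $\Phi_v(E)$. Shifting the filtration does not change its isomorphism class.

\subsection{Compatibility with isomonodromy}

The group $T_W(E)$ classifies extensions of $E_W$ by itself, or equivalently of $\OO$ by $\mathcal End(E_W)$. Applying $\Fr^*$ to extensions and inverting $p$ gives a $\sigma$-linear map
\[
\varphi:T_W(E)[1/p]\to T_W(\Fr^*E)[1/p]=T_W(\Phi_vE)[1/p].
\]
Part (1) below is a version of \cite[Lemma 10.4.8]{LL25}.

\begin{lemma}\label{lem:horizontal}
Let $I$ be a model over $W_m$.
\begin{enumerate}
\item The generic fibre of $\Fr^*I$ is the isomonodromic deformation of that of $\Fr^*E$.
\item Suppose $m=n+1\ge2$ and $M=I+\sum_{|\alpha|=n}\xi_\alpha t^\alpha$, with $\xi_\alpha\in T_W(E)$. Then the generic fibre of $\Fr^*M$ is isomonodromic modulo $\ft^{np}$, and its leading term in degree $np$ is $\sum_\alpha\varphi(\xi_\alpha)t^{p\alpha}$.
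\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $W_m^+=W[u_1,\dots,u_d]/(u)^m$, and map $W_m\to W^+_m$ by $t_j\mapsto pu_j$. This map is an isomorphism after inverting $p$. The Frobenius $\sigma$ extends by $u_j\mapsto p^{p-1}u_j^p$. We mark base change to these rings with a superscript $+$.

Modulo $p$, the map $\fC_m^+\to\fC_m$ factors through the closed fibre. This gives a morphism $r:\fC^+_m/p\to\fC_1/p$ over $W\to W^+_m$. The local retractions used to define $E^\iso$ lift $r$, and the gluing that defines $E^\iso$ is \eqref{eq:taylor}. Hence $r^*$ takes any flat bundle on $\fC_1$ to a deformation whose generic fibre is isomonodromic. In particular there is an isomorphism $I^+[1/p]\simeq r^*E[1/p]$ that is the identity at $u=0$.

We have $r\circ\Fr^+=\Fr\circ\, r$ modulo $p$, and both sides lie over the same ring map $W\to W^+_{pm}$. After inverting $p$ we get isomorphisms of deformations
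\[
(\Fr^*I)^+\simeq(\Fr^+)^*I^+\simeq(\Fr^+)^*r^*E\simeq r^*\Fr^*E,
\]
which proves (1).

(2) Represent $\xi_\alpha$ by a \v Cech cocycle $(a_\alpha,b_\alpha)$. Then $M$ is obtained from $I$ by multiplying the transition maps by $1+\sum a_\alpha t^\alpha$ and adding $\sum b_\alpha t^\alpha$ to the connection. Substitute this into the local pullbacks and into \eqref{eq:taylor}.

Modulo $\ft^{np+1}$, the transition maps and connection of $\Fr^*I$ change by a sum over $\alpha$ of terms divisible by $t^{p\alpha}$. The coefficient of $t^{p\alpha}$ is the first-order variation of these formulas in the direction $(a_\alpha,b_\alpha)$, evaluated at $t=0$. The same variation is the off-diagonal entry in the formulas for $\Fr^*$ of the self-extension of $E$ with cocycle $(a_\alpha,b_\alpha)$. So its class is $\varphi(\xi_\alpha)$. Now apply (1).
\end{proof}

\subsection{Frobenius detects the Hodge filtration}

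The next lemma is a form of Mazur's theorem with coefficients. Compare \cite[\S IV]{Fal89}.

\begin{lemma}\label{lem:mazur}
Suppose that $\HH^1(\cC_W/F^0)$ is torsion-free, and let $\xi\in T_W(E)$. If $\varphi(\xi)$ lies in the image of $T_W(\Phi_vE)$, then $\bar\xi\in p\,\HH^1(\cC_W/F^0)$.
\end{lemma}

\begin{proof}
Put $\mathcal N=\mathcal End(\widetilde E)=\sum_jp^{-j}F^j\mathcal End(E_W)$, so that $\Fr^*\mathcal N=\mathcal End(\Phi_vE)$. Consider the complex
\[
\widetilde\cC=\sum_jp^{-j}F^j\cC_W=[\mathcal N\to p^{-1}\mathcal N\otimes\Omega^1(\log B_s)].
\]
The group $\HH^1(\widetilde\cC)$ classifies extensions of lattices $0\to\mathcal N\to P\to\OO\to0$ with $p\nabla_\partial P\subset P$. Such a $P$ satisfies $\nabla^j_\partial P\subset p^{-\min(j,2w+1)}P$, so it is small. Thus $\Fr^*$ defines a morphism of Zariski stacks, from these extensions to flat extensions of $\OO$ by $\Fr^*\mathcal N$.

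We claim that this morphism is an equivalence. The claim is local, so choose a coordinate $z$ and the lift $z\mapsto z^p$. Then
\begin{equation}\label{eq:cartier}
\Fr^*\mathcal N=\bigoplus_{a=0}^{p-1}z^a\otimes\mathcal N,\qquad
\nabla_\partial(z^a\otimes e)=z^a\otimes(a+p\nabla_\partial)e .
\end{equation}
Our morphism comes from the map of two-term complexes that identifies $\widetilde\cC$ with the summand $a=0$. The other summands are acyclic, because $p\nabla_\partial$ is topologically nilpotent on $\mathcal N$. This proves the claim.

So $\Fr^*:\HH^1(\widetilde\cC)\to T_W(\Phi_vE)$ is bijective. After inverting $p$ it is $\varphi$. The hypothesis therefore says that $\xi$ lies in the image of $\HH^1(\widetilde\cC)$ in $T_W(E)[1/p]$. In the sum defining $\widetilde\cC$, the terms with $j\ge0$ lie in $F^0\cC_W[1/p]$ and the others lie in $p\,\cC_W$. So $\widetilde\cC$ maps into $p(\cC_W/F^0)$, and the lemma follows.
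\end{proof}

\subsection{The main technical result}

\begin{proposition}\label{prop:key}
Let $E$ and $E'$ be Hodge bundles. The following hold for almost all $v$.
\begin{enumerate}
\item If $n(E')<\infty$ and $\Phi_v(E')\simeq E_W$, then $m_v(E)=p\cdot n(E')$.
\item If $n(E)=\infty$ and $\Phi_v(E)\simeq E_W$, then $m_v(E)=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $n=n(E')$, and let $\cC'$ be the complex attached to $E'$. We first work over $K$. Let $I=(E')^\iso_{n+1}$, and choose a transverse filtration on its reduction modulo $\ft^n$. Then $o(I)\ne0$. By \eqref{eq:surj} there is a class
\[
\xi=\sum_{|\alpha|=n}\xi_\alpha t^\alpha\in T_K(E')\otimes\gr^n\quad\text{with}\quad\bar\xi=-o(I).
\]
The deformation $M=I+\xi$ has a transverse filtration.

For almost all $v$, the objects $I$, $\xi$, $M$ and this filtration are defined over $W$, the group $\HH^1(\cC'_W/F^0)$ is torsion-free, and some $\bar\xi_\alpha$ is not divisible by $p$ in it. Suppose also that $\Phi_v(E')\simeq E_W$. Then $\Phi_v(M)$ reduces to a deformation of $E$ over $W_{np+1}$. By Lemma \ref{lem:horizontal} it is a model modulo $\ft^{np}$, with leading term
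\[
\delta(\Phi_vM)=\sum_\alpha\varphi(\xi_\alpha)\,t^{p\alpha}.
\]
This is not integral, by Lemma \ref{lem:mazur}. Lemma \ref{lem:models} now gives $m_v(E)=np$.

(2) By Lemma \ref{lem:n}(3), a model $M$ over $W_m$ has a transverse filtration. By Lemma \ref{lem:horizontal}(1), $\Phi_v(M)$ is then a model over $W_{pm}$. Start with $m=1$ and iterate.
\end{proof}

\section{Frobenius on the summands of a Picard--Fuchs equation}\label{sec:summands}

\subsection{The permutation}

Let $H$ be the $i$-th relative logarithmic de Rham cohomology of $\overline Y\to\overline C_s$. It is the Hodge bundle attached to $\LL$ \cite{Ste76}. Choose a point of $C_s(K)$ over $x$, and call it $x$ again. We use two theorems from \cite{Fal89}.

\begin{itemize}
\item[(F1)] For almost all $v$, the logarithmic crystalline Frobenius induces an isomorphism of flat bundles $\phi:\Phi_v(H)\simeq H_W$ \cite[Theorem 6.2]{Fal89}. On the fibre at $x$ it gives the crystalline Frobenius of $H^i_{dR}(Y_x)\otimes K_v$.
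\item[(F2)] The $p$-adic \'etale cohomology of a smooth projective variety over $K_v$ with good reduction is crystalline, and $D_{\rm cris}$ takes it to de Rham cohomology with its crystalline Frobenius. This is compatible with pullback, products and Poincar\'e duality \cite[\S V]{Fal89}.
\end{itemize}

After enlarging $K$, we can write $H$ as a filtered direct sum of absolutely irreducible Hodge bundles. Indeed, such a decomposition exists over $\CC$ by \cite[1.13]{Del87}. The existence of the corresponding filtered idempotents is an algebraic condition, so they can be found over $\overline\Q$. By Krull--Schmidt, the resulting summands are isomorphic over $\CC$ to the original ones.

Let $E_1,\dots,E_c$ represent the distinct flat bundles among these summands, and let $a_j$ be their multiplicities. The algebra of horizontal endomorphisms of $H$ is $A_{dR}=\prod_jM_{a_j}(K)$. Let $Z_{dR}=K^c$ be its centre, with primitive idempotents $e_1,\dots,e_c$. For almost all $v$ we have $\End(H_W)=\prod_jM_{a_j}(W)$.

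Define a $\sigma$-linear algebra endomorphism of $A_{dR}\otimes K_v$ by
\[
\phi_v(a)=\phi\circ\Fr^*(a)\circ\phi^{-1}.
\]
Restriction to $x$ embeds $A_{dR}$ in $\End H^i_{dR}(Y_x)$, and there $\phi_v$ is conjugation by the crystalline Frobenius. So $\phi_v$ is bijective, and it permutes the $e_j$.

Suppose $\phi_v(e_j)=e_k$. The projector onto a copy of $E_j$ preserves the filtration. So $\phi_v$ takes it to an idempotent of $\End(H_W)$, whose image is isomorphic to $\Phi_v(E_j)$. This idempotent has rank one in $M_{a_k}(W)$. Hence
\begin{equation}\label{eq:perm}
\phi_v(e_j)=e_k\quad\Longrightarrow\quad\Phi_v(E_j)\simeq E_{k,W}.
\end{equation}

\subsection{Split primes}

\begin{proposition}\label{prop:summands}
Let $E$ be a direct sum of copies of the $E_j$.
\begin{enumerate}
\item We have $\Phi_v(H)\simeq H_W$ for almost all $v$.
\item There is a number field $K'\supset K$ such that $\Phi_v(E)\simeq E_W$ for almost all $p$ that split completely in $K'$, and all $v\mid p$.
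\item Assume \textup{(b)}, and let $E'$ be a direct sum of copies of the $E_j$ whose monodromy is a Galois conjugate of that of $E$. Then, after enlarging $K$, we have $\Phi_v(E')\simeq E_W$ for infinitely many $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) restates (F1).

(2) Let $A\subset\End H^i(Y_x,\Q)$ be the commutant of the monodromy of $\LL$ on $C_s$. Its centre is $Z$, by the choice of $\Pi$. Let $\mathcal T$ be a smooth projective compactification of the fibre square of $Y$ over $C_s$. By Deligne's theorem \cite[4.1.1]{Del71}, the monodromy invariants in $H^*(Y_x\times Y_x,\Q)$ are the image of $H^*(\mathcal T,\Q)$. So $A$ is the image of
\begin{equation}\label{eq:image}
H^*(\mathcal T)\longrightarrow H^*(Y_x\times Y_x)\longrightarrow\End H^i(Y_x).
\end{equation}
Here the second map is a K\"unneth projection followed by Poincar\'e duality, and we omit Tate twists.

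By the comparison theorems over $\CC$, the image of \eqref{eq:image} is $A_{dR}$ in de Rham cohomology and $A\otimes\Q_p$ in \'etale cohomology. So $\Gal(\overline K/K)$ acts on $A\otimes\Q_p$, and on its centre $Z\otimes\Q_p$, by algebra automorphisms. Enlarge $N$ so that $K$ is unramified and $Y_x\times Y_x\to\mathcal T$ has good reduction outside $N$. For $v\mid p$ with $p\nmid N$, (F2) shows that $A\otimes\Q_p$ is crystalline, and gives an isomorphism of algebras $A\otimes_\Q B_{\rm cris}\simeq A_{dR}\otimes_KB_{\rm cris}$. Taking centres, we get
\begin{equation}\label{eq:dcris}
D_{\rm cris}(Z\otimes\Q_p)=(Z_{dR}\otimes_KK_v,\ \phi_v).
\end{equation}

Fix $p\nmid N$. The \'etale algebra $Z\otimes\Q_p$ has dimension $c$, so the Galois action on it has image of order at most $c!$. The action is unramified at places not dividing $Np$, by good reduction. It is also unramified at the places above $p$, since a crystalline representation with finite image is unramified. It thus factors through an extension of $K$ of degree at most $c!$ that is unramified outside $N$.

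By the Hermite--Minkowski theorem there are only finitely many such extensions. Let $K'$ be their compositum, which does not depend on $p$. If $p\nmid N$ splits completely in $K'$, then $K_v=\Q_p$, and its Galois group acts trivially on $Z\otimes\Q_p$. By \eqref{eq:dcris}, $\phi_v$ is then the identity on $Z_{dR}\otimes K_v$. So it fixes every $e_j$, and \eqref{eq:perm} gives (2).

(3) A motivated class is built from algebraic cycles and inverses of hard Lefschetz isomorphisms. Its de Rham component is therefore defined over a number field, and is fixed by almost all crystalline Frobenii. So after enlarging $K$ to a Galois extension of $\Q$, the Betti--de Rham comparison gives $Z_{dR}=Z\otimes_\Q K$, and $\phi_v=1\otimes\sigma$ on $Z\otimes K_v$ for almost all $v$.

Index the idempotents $e_j$ by the homomorphisms $\chi:Z\to K$. Then $\phi_v(e_\chi)=e_{\mathrm{Frob}_v\circ\chi}$. On the Betti side, conjugating the monodromy of $E_\chi$ by $\gamma\in\Aut(\CC)$ gives the monodromy of $E_{\gamma\circ\chi}$. Suppose $E'$ is the conjugate of $E$ by $\gamma$. By \eqref{eq:perm}, $\Phi_v(E')\simeq E_W$ for almost all $v$ with $\mathrm{Frob}_v=\gamma^{-1}|_K$. There are infinitely many such $v$, by Chebotarev's theorem.
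\end{proof}

\section{Proof of the main theorems}

We return to Notation \ref{notation}, and make the reductions of \S\ref{ss:specialize} and \S\ref{ss:curves}. After enlarging $K$ and $N$, the flat bundle $E^\flat$ is a direct sum of copies of the $E_j$. This makes it a Hodge bundle.

\subsection{The first denominator}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $n=n(E^\flat)$, and take $K'$ from Proposition \ref{prop:summands}(2). For almost all $p$ split in $K'$ and all $v\mid p$, we have $\Phi_v(E^\flat)\simeq E^\flat_W$. Propositions \ref{prop:curve} and \ref{prop:key} give
\[
m_v(E)=m_v(E^\flat)=np.
\]
If $E$ is a Picard--Fuchs equation, then $E^\flat\simeq H$. By Proposition \ref{prop:summands}(1), the same argument then applies at almost all $v$. This proves (1).

If the leaf is algebraic, it is integral by Lemma \ref{lem:orbit}. After specializing the ring of definition, $m_v(E)=\infty$ for almost all $v$, so $n=\infty$. Conversely, suppose that (a) holds and $n=\infty$. Then $g^*\V$ has finite orbit by Corollary \ref{cor:adjoint}. So does $\V$, by Proposition \ref{prop:curve}, and the leaf is algebraic.
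\end{proof}

\subsection{Algebraicity}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:orbit}, it suffices to show that an $\omega(p)$-integral leaf gives a finite orbit. After our reductions, the hypothesis gives $m_v(E^\flat)/p\to\infty$, and it suffices to show that $g^*\V$ has finite orbit.

(a) Infinitely many primes split completely in $K'$, so Theorem \ref{thm:B} forces $n=\infty$. Now apply Corollary \ref{cor:adjoint}.

(b) Let $E'$ be a direct sum of copies of the $E_j$ whose monodromy is a conjugate of $g^*\V$. If $n(E')$ were finite, Propositions \ref{prop:summands}(3) and \ref{prop:key}(1) would give $m_v(E^\flat)/p=n(E')$ for infinitely many $v$, a contradiction. So every conjugate has infinite Hodge order, and Corollary \ref{cor:finite} applies.

(c) The algebraic monodromy group of $g^*\V$ is connected and semisimple, so it is trivial or $SL_2$. In the first case the orbit is a point. In the second, Lemma \ref{lem:rank2} shows that $E^\flat$ is of geometric origin with $i=1$. So case (b) applies to $E^\flat$ and the family $(\overline C,B)\to S$.
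\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
Finiteness of the orbit is invariant under Galois conjugation. So if the leaf is algebraic, all the conjugate leaves are integral by Lemma \ref{lem:orbit}. Conversely, the direct sum of the finitely many conjugates of $\V$ is of geometric origin and has rational traces. If each conjugate has an $\omega(p)$-integral leaf, so does this sum. It has finite orbit by Theorem \ref{thm:A}(a), and hence so does its summand $\V$.
\end{proof}

\begin{example}\label{ex:shimura}
Take a quaternion algebra over a real quadratic field that is split at exactly one real place. Let $X_s$ be the compact Shimura curve defined by a torsion-free congruence subgroup of its norm one units. Let $\V$ be the unitary local system of rank two given by the other real place. It is of geometric origin, by the construction in Lemma \ref{lem:rank2}. Let $S$ be the moduli space of curves with a level structure.

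The Hodge filtration of $\V$ is trivial, so $n=\infty$. By Theorem \ref{thm:B}, the leaf has no denominators at a set of primes of positive density. However, the Galois conjugate of $\V$ is Fuchsian, and it has infinite orbit because the mapping class group acts properly on Teichm\"uller space. So the leaf is transcendental. Thus Theorem \ref{thm:B}(2) needs its hypothesis, and the primes that do not split are needed in cases (b) and (c).
\end{example}

\section{The $p$-curvature conjecture for summands}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Take $S=\Spec R$, and make the reductions of \S\ref{ss:specialize} and \S\ref{ss:curves}. Unitarity and finiteness of the monodromy can be tested on a subgroup of finite index. The $p$-curvature of $E^\flat$ vanishes on $C_s$, and hence everywhere. So we may replace $E$ by $E^\flat$.

By Proposition \ref{prop:summands}(2), $E_W\simeq\Fr^*\widetilde E$ for infinitely many $v$. We have $\widetilde E/p=\gr_FE_W/p$, and on this bundle $p\nabla_\partial$ acts as the Higgs field $\theta=\gr_F\nabla_\partial$. As in \eqref{eq:cartier}, $E_W/p$ is locally the sum of the pieces $z^a\otimes\widetilde E/p$, on which $\nabla_\partial$ acts as $a+\theta$. Since $\partial^p=\partial$ modulo $p$ and $\theta^p=0$, the $p$-curvature acts on each piece as
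\[
(a+\theta)^p-(a+\theta)=-\theta .
\]
Thus $\theta$ vanishes modulo infinitely many $v$, and so $\theta=0$. The Hodge metric is then flat, and $\V$ is unitary.

Now assume (a). The local system $\fg$ is unitary and is isomorphic to each of its Galois conjugates. So the isotypic components of $\End(\LL)_\CC$ whose type occurs in $\fg$ form a unitary local system defined over $\Q$. It has an invariant lattice, and hence finite monodromy. Therefore $G^{\rm ad}$ is finite. Since $G$ is connected and semisimple after our reduction, it is trivial.
\end{proof}

\begin{thebibliography}{KKMS73}

\bibitem[And96]{And96} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996), 5--49.

\bibitem[And04]{And04} Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, in Geometric aspects of Dwork theory, de Gruyter, 2004, 55--112.

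\bibitem[CS08]{CS08} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008), 1271--1331.

\bibitem[Del70]{Del70} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem[Del87]{Del87} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem[EG20]{EG20} H.~Esnault and M.~Groechenig, \emph{Rigid connections and $F$-isocrystals}, Acta Math. 225 (2020), 103--158.

\bibitem[EG23]{EG23} H.~Esnault and M.~Groechenig, \emph{Cristallinity of rigid flat connections revisited}, arXiv:2309.15949.

\bibitem[EG26]{EG26} H.~Esnault and M.~Groechenig, \emph{The Grothendieck--Katz conjecture for privileged local systems}, arXiv:2606.16873.

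\bibitem[EK24]{EK} H.~Esnault and M.~Kerz, \emph{A non-abelian version of Deligne's Fixed Part Theorem}, arXiv:2408.13910 (revised version, which includes the non-proper case).

\bibitem[Fal89]{Fal89} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989, 25--80.

\bibitem[Kat72]{Kat72} N.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972), 1--118.

\bibitem[KKMS73]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[LL25]{LL25} Y.~H.~J.~Lam and D.~Litt, \emph{Algebraicity and integrality of solutions to differential equations}, arXiv:2501.13175.

\bibitem[LL26]{LL26} Y.~H.~J.~Lam and D.~Litt, \emph{$p$-curvature and non-abelian cohomology}, arXiv:2601.07933.

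\bibitem[LSZ19]{LSZ19} G.~Lan, M.~Sheng and K.~Zuo, \emph{Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups}, J. Eur. Math. Soc. 21 (2019), 3053--3112.

\bibitem[Ren26]{Ren26} F.~Ren, \emph{$K3$ Picard--Fuchs equations with initial conditions in the Hodge line}, arXiv:2611.31120.

\bibitem[Ste76]{Ste76} J.~Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976), 229--257.

\bibitem[Zuc79]{Zuc79} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979), 415--476.

\end{thebibliography}

\end{document}
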